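\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{float}

\def\E{\mathop{\mathbb{E}}}
\def\R{\mathbb{R}}
\def\eps{\epsilon}
\def\del{\delta}
\def\1{\mathbf{1}}
\def\sgn{\mathrm{sgn}}
\def\opt{\mathrm{opt}}
\def\Rad{\mathrm{Rad}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}
\newtheorem{prop}{Proposition}

\begin{document}

\title{Iterated Splitting: Learning Halfspaces over 3-Sparse Vectors\\ from $n^{3/2+\delta}$ Examples}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a polynomial-time algorithm that agnostically learns halfspaces over $3$-sparse vectors in $\{-1,0,1\}^n$ from $n^{3/2+\del}$ examples, for every fixed $\del>0$ and every fixed accuracy. Nothing is assumed about the distribution, the labels or the weights. Daniely, Linial and Shalev-Shwartz showed that $\tilde O(n^2)$ examples suffice for an efficient learner, and that $n^{3/2-\del}$ do not if random 3-SAT is hard to refute at that density. They conjectured that $\tilde O(n^{3/2})$ suffice. Our result shows that their exponent $3/2$ is correct, although it does not reach the polylogarithmic overhead in the conjecture.

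The difficulty is that the weights may occupy polynomially many scales, so that a halfspace does not reduce to a few parity constraints. We deal with this by writing the weight of one variable as a sum of two random shares, neither of which identifies the variable. The shares are built from the unlabeled examples by iterating short random walks. An entropy argument shows that each iteration either hides the variable or increases a bounded potential.
\end{abstract}

\section{Introduction}

The number of examples needed to learn a class of functions and the number needed to learn it in polynomial time can be very different. Measuring this difference is a basic problem in learning theory, and it is closely tied to the average-case complexity of constraint satisfaction problems.

One of the simplest natural classes with such a gap is the class of halfspaces over sparse vectors. An instance is a vector $x\in\{-1,0,1\}^n$ with at most three non-zero coordinates, and a hypothesis has the form $\sgn(\langle w,x\rangle+b)$. In the agnostic model the labels are arbitrary. The learner may output any classifier, and has to predict nearly as well as the best halfspace. Since the VC dimension is at most $n+1$, a learner with unlimited time needs $O(n)$ examples for constant accuracy.

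Daniely, Linial and Shalev-Shwartz \cite{DLS13} proved that an efficient learner using $O(n^{1+\mu})$ examples would refute random 3-SAT formulas with $O(n^{1+\mu})$ clauses, which is believed to be impossible for $\mu<1/2$. They also gave an efficient learner that reaches excess error $\eps$ with $O(n^2\log^3 n/\eps^2)$ examples. They asked for the gap to be closed, and conjectured that $\tilde O(n^{3/2}/\eps^2)$ examples suffice.

\subsection{Our results and techniques}

We close the gap in the exponent. For every $\del>0$ we give an efficient agnostic learner that uses $O(n^{3/2+\del}+\eps^{-C})$ examples, where $C$ depends only on $\del$.

\begin{itemize}
\item The guarantee holds for every distribution and for arbitrary real weights. Under the assumption of \cite{DLS13}, the exponent $3/2$ cannot be lowered.
\item The learner solves a semidefinite program whose feasible set depends only on the unlabeled examples. This set contains every halfspace, and it correlates poorly with random labels.
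\item We fall short of the conjecture as literally stated in two ways. The overhead is $n^\del$ in place of a power of $\log n$, and the bound $O(n^{3/2+\del}/\eps^2)$ follows only for $\eps\ge n^{-1/C}$. The degree of the running time also grows as $\del\to0$.
\end{itemize}

An example is a triple of variables $(i,j,k)$, and a halfspace labels it by the sign of $w(i)+w(j)+w(k)$. Comparisons between two numbers are well suited to semidefinite programming, so we try to remove the third summand. Suppose that $R$ and $Z$ are short signed lists of variables with $w(k)\approx w(Z)-w(R)$. Then the label is decided by comparing a number determined by $(i,R)$ with a number determined by $(j,Z)$. Such approximate identities can be derived from the triples whose sum is close to zero. They are useful if neither side reveals $k$, even when two triples through $k$ are presented together.

Our main technical result is that such identities exist in every set of $n^{3/2+\del}$ triples in which no pair of variables is repeated. We start from the trivial way of splitting a variable into two shares, and give two operations that produce new splittings from old ones. When neither operation increases the uncertainty that the shares leave about the variable, the required hiding property follows from the chain rule.

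Section~\ref{sec:related} discusses earlier work and Section~\ref{sec:model} states the theorems. Section~\ref{sec:algorithm} constructs the semidefinite relaxation, and Section~\ref{sec:reduction} turns it into a learner. Section~\ref{sec:spectral} explains why spectral refutation does not apply directly. The proofs for the relaxation are in Section~\ref{sec:analysis}.

\subsection{Related work}
\label{sec:related}

\subsubsection*{Tradeoffs between time and examples}

The first separations between statistical and computational sample complexity used cryptographic constructions \cite{DGR99,Ser00}. Berthet and Rigollet \cite{BR13} obtained one for sparse principal components from the planted clique problem. The separation in \cite{DLS13} rests on a strengthening of Feige's hypothesis on random 3-SAT \cite{Fei02}.

On the algorithmic side, Hazan, Kale and Shalev-Shwartz \cite{HKS12} showed that comparisons among $n$ ordered items can be learned efficiently from $\tilde O(n)$ examples, because the comparison matrix has a factorization of logarithmic norm. Learning with factorization norms is studied in \cite{SS05}, and its transductive form in \cite{SS14}.

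\subsubsection*{Refutation of constraints of odd arity}

Random constraints of arity three can be refuted at density about $n^{3/2}$ by pairing constraints that share a variable and bounding the norm of the resulting matrix \cite{FGK05,CGL07,AOW15}. Barak and Moitra \cite{BM16} turned this into a bound on the Rademacher complexity of a relaxation of the tensor nuclear norm. The method extends to arbitrary hypergraphs with random signs \cite{AGK21,GKM22,HKM23}. These results concern variables over a bounded domain, or tensors of small nuclear norm.

\subsubsection*{Comparison with previous work}

The learner of \cite{DLS13} fixes one of the three variables and applies \cite{HKS12} to each of the resulting $O(n)$ problems. To our knowledge its exponent $2$ is the best in the literature.

Several of our ingredients come from the papers above. The pairing step and the separate treatment of frequent pairs are standard in refutation, and our normalization by degrees is in the style of \cite{HKM23}. The dyadic decomposition of a comparison is classical. Long derivations from constraints of arity three were used by Kothari and Manohar \cite{KM24} for locally correctable codes. Conditionally independent copies are a standard source of entropy inequalities \cite{ZY98}. The plan of optimizing an entropic potential and testing the optimum against such copies is that of Gowers, Green, Manners and Tao \cite{GGMT25}. Stopping a random walk when its entropy stops growing is a form of ball growing, as in \cite{ABS15}. The new parts are the potential for splittings, the inequality in Proposition~\ref{prop:hide}, and the way in which the scales of the weights are handled.

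\section{Model and results}
\label{sec:model}

\subsubsection*{Halfspaces over sparse vectors}

\begin{defn}
Let $C_{n,d}$ be the set of vectors in $\{-1,0,1\}^n$ with at most $d$ non-zero coordinates. For a distribution $\mathcal D$ on $C_{n,d}\times\{\pm1\}$, the error of a classifier $f$ is $\Pr_{(x,y)\sim\mathcal D}[f(x)\ne y]$. We write $\opt$ for the least error of a halfspace $x\mapsto\sgn(\langle w,x\rangle+b)$ with $w\in\R^n$ and $b\in\R$.
\end{defn}

\begin{thm}
\label{thm:learn}
For every $\del>0$ there are a constant $C$ and a randomized algorithm with the following property. Given $\eps\in(0,1/2]$ and $O(n^{3/2+\del}+\eps^{-C})$ independent examples from any distribution on $C_{n,3}\times\{\pm1\}$, the algorithm outputs a classifier that has error at most $\opt+\eps$ with probability at least $9/10$. The algorithm and the classifier both run in time $(n/\eps)^{O_\del(1)}$.
\end{thm}

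The lower bound in \cite[Theorem 3.1]{DLS13} is proved with $\eps=1/100$, so it applies to the regime covered by Theorem~\ref{thm:learn}. Our proof also gives the bound $O(n^{d/2+\del}+\eps^{-C})$ on $C_{n,d}$ for every fixed $d$ divisible by $3$, with $C$ depending on $d$ and $\del$.

\subsubsection*{Threshold functions on triples}

\begin{defn}
Let $V_1,V_2,V_3$ be disjoint classes of $N$ vertices each. A \emph{triple} is an element of $V_1\times V_2\times V_3$. Given real weights $w(v)$ on the vertices, let $s(e)$ be the sum of the weights in the triple $e$. If $s$ never vanishes, we call $f=\sgn(s)$ a \emph{threshold function}.
\end{defn}

For a compact set $\mathcal H\subseteq\R^M$, let $\Rad(\mathcal H)=\E\max_{u\in\mathcal H}\langle\sigma,u\rangle$, where $\sigma$ is uniform in $\{\pm1\}^M$.

\begin{thm}
\label{thm:relax}
For every $\del\in(0,1)$ there is a constant $C$ such that the following holds for $\eps\in(0,1/2]$ and $N\ge\eps^{-C}$. Given any list of triples $e_1,\dots,e_M$ with $N^{3/2+\del}\le M\le N^3$, one can construct in time $N^C$ a semidefinite description of a convex set $\mathcal H\subseteq[-1,1]^M$ such that
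\begin{enumerate}
\item $(f(e_1),\dots,f(e_M))\in\mathcal H$ for every threshold function $f$, and
\item $\Rad(\mathcal H)\le\eps M$.
\end{enumerate}
\end{thm}

\section{The algorithm}
\label{sec:algorithm}

We describe the construction in Theorem~\ref{thm:relax}. Set
\[
\eta=1/\lceil 13/\del\rceil,\qquad \bar r=3/\eta,\qquad \bar t=(\bar r+3)/\eta .
\]
A family $E$ of triples is \emph{linear} if any two members share at most one vertex, and \emph{large} if $|E|\ge N^{3/2+11\eta}$. Most of the work concerns one large linear family $E$. Let $e$ be a uniformly random member of $E$.

For jointly distributed random variables $A$ and $B$, we write $P(A\mid B)$ for the conditional probability of the observed value of $A$ given the observed value of $B$, and
\[
h(A\mid B)=-\log_N P(A\mid B).
\]
Both are random variables, and $h$ obeys the chain rule at every outcome.

\subsubsection*{Splittings and experiments}

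A \emph{share} is a random sequence of signed vertices in which the length, the signs and the class of each entry are fixed. A share of length $\ell$ takes at most $N^\ell$ values. We write $-R$ for the share $R$ with its signs reversed. Given weights, $w(R)$ is the signed sum of the weights in $R$.

\begin{defn}
A \emph{splitting} is a joint distribution $(v;L,R)$, where $L$ and $R$ are shares and the \emph{root} $v$ is distributed as the vertex of $e$ in some fixed class.
\end{defn}

The intended meaning is $w(v)\approx w(L)+w(R)$, but the construction never refers to weights.

Given a splitting, let $i$ be the vertex of $e$ in the class of the root, and draw $(L,R)$ from the splitting conditioned on $v=i$. Thus $(L,R)$ is independent of $e$ given $i$. Call the other two vertices of $e$, in the order of their classes, $j$ and $k$. This is the first \emph{orientation}. The second orientation exchanges the names $j$ and $k$, and also the names $L$ and $R$. In either orientation we form the shares
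\[
X=(k,R),\qquad Y=(-j,-L).
\]
Their joint distribution defines a random walk on the values of $X$: one step draws $Y$ given the current $X$, and then a new $X$ given that $Y$. Let $Z_t$ be the position after $t$ steps from $X$, using fresh randomness. Thus $Z_0=X$, and $Z_t$ is independent of $(e,L,R)$ given $X$.

\begin{defn}
\label{def:exp}
An \emph{experiment} consists of a splitting, an orientation and an integer $0\le t\le\bar t$. Its outcome is $(e,L,R,Z)$, where $Z=Z_t$. Let $R'$ be a further variable, drawn from the distribution of $R$ given $(k,Z)$ using fresh randomness. The two splittings \emph{derived} from the experiment are
\[
(k;\,Z,\,-R)\qquad\text{and}\qquad(i;\,L,\,R').
\]
The splittings of \emph{level} $0$ are $(v;v,\emptyset)$, one for each class. The splittings of level $r+1$ are those derived from experiments on splittings of level $r$.
\end{defn}

Shares of level $r$ have length at most $r+1$. From now on, experiments are performed only on splittings of level at most $\bar r$. There are $O_\del(1)$ of them.

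\subsubsection*{The convex set of an experiment}

Let $\mathcal O$ be the event
\begin{equation}
\label{eq:orient}
h(e\mid j,L)+h(k\mid R)\ \ge\ h(e\mid k,R)+h(j\mid L),
\end{equation}
with strict inequality in the second orientation. The events $\mathcal O$ of the two orientations are complementary. An outcome is \emph{hidden} if
\begin{align}
P(e\mid k,R)&\le N^{-\eta},\label{eq:H1}\\
P(e\mid k,R)\sqrt{P(k\mid R)}&\le N^{-\eta}P(i\mid R),\label{eq:H2}\\
P(e\mid k,R)\sqrt{P(k\mid Z)}&\le N^{-\eta}P(j\mid Z).\label{eq:H3}
\end{align}
Let $\mathcal G$ be the event that $\mathcal O$ holds and the outcome is hidden.

A \emph{cell} is a value $c$ of $(k,R,Z)$, and an \emph{item} of $c$ is a value of $(e,L)$ that can occur with $c$. To two items $(e,L)$ and $(\tilde e,\tilde L)$ of $c$ we assign the \emph{row} $(i,L,\tilde i,\tilde L,R)$ and the \emph{column} $(j,\tilde j,Z)$. The vertex $k$ is not recorded in either of them. For a matrix $W$ indexed by rows and columns, let $W_c$ be the matrix indexed by the items of $c$ that is read off from $W$ in this way.

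Recall that $\gamma_2(W)\le a$ means that the entries of $W$ are inner products between row vectors and column vectors of length at most $\sqrt a$. Let $\mathcal K\subseteq\R^E$ be the set of all functions
\[
u(e)=\E\big[\1_{\mathcal G}\,\phi_{(k,R,Z)}(e,L)\ \big|\ e\big],
\]
where $\phi_c$ is a real vector indexed by the items of $c$, and there is a matrix $W$ with $\gamma_2(W)\le1$ such that every $W_c$ is symmetric and satisfies $W_c\succeq\phi_c\phi_c^T$. By taking Schur complements, these are semidefinite constraints. The set $\mathcal K$ is convex and symmetric about the origin.

\begin{figure}[H]
\begin{center}
\fbox{\parbox{0.95\textwidth}{
{\bf Algorithm: Iterated Splitting.}
\begin{enumerate}
\item While some pair of vertices lies in at least $\lceil N^\eta\rceil$ remaining entries of the list, remove $\lceil N^\eta\rceil$ such entries and call them a group.
\item Color the remaining entries greedily, so as to partition them into at most $3\lceil N^\eta\rceil$ linear families.
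\item For each large family $E$, compute all experiments of level at most $\bar r$. Let $\mathcal K_E$ be $N^{\eta/4}$ times the Minkowski sum of their sets $\mathcal K$.
\item Let $\mathcal H_0\subseteq\R^M$ consist of the vectors that
\begin{itemize}
\item lie in $\mathcal K_E$ on each large family $E$, and vanish on the other families;
\item for $a=1,2,3$, are given on the groups whose common pair avoids $V_a$ by a matrix of $\gamma_2$-norm at most $N^{\eta/4}$, with a row for each such group and a column for each vertex of $V_a$.
\end{itemize}
\item Return the set $\mathcal H$ of vectors in $[-1,1]^M$ at $\ell_1$-distance at most $2\eps M$ from $\mathcal H_0$.
\end{enumerate}
}}
\end{center}
\end{figure}

The analysis of a large family has four steps.
\begin{itemize}
\item \textbf{Step 1.} Conditions (\ref{eq:H1})--(\ref{eq:H3}) imply that $\mathcal K$ has small Rademacher average.
\item \textbf{Step 2.} The sign of a sum of three numbers is a short combination of product functions, provided that the sum is not much smaller than the third number.
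\item \textbf{Step 3.} Given the weights, each triple selects a splitting that is accurate at its own scale and that the next level cannot improve. Almost all selected outcomes are hidden.
\item \textbf{Step 4.} The selection is itself decided by signs of sums of three numbers. Hence every threshold function is close to $\mathcal K_E$.
\end{itemize}

\subsubsection*{Running time}

Each experiment has $N^{O(1/\del)}$ outcomes. Its distribution is obtained from the uniform distribution on $E$ by $O_\del(1)$ conditionings and matrix products, so it can be computed exactly in time $N^{O_\del(1)}$. All variables of the semidefinite program are bounded. Relaxing its constraints by an inverse polynomial changes the bounds below by an inverse polynomial, so the ellipsoid method optimizes a linear function over $\mathcal H$ to the accuracy we need. We omit this rounding error from the notation.

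\section{Reduction of learning to the relaxation}
\label{sec:reduction}

Here we derive Theorem~\ref{thm:learn} from Theorem~\ref{thm:relax}.

Write a vector in $C_{n,3}$ as the list of its signed non-zero coordinates, padded to length three with a null symbol. This makes it a triple for any $N\ge2n+1$. Give the symbol $\pm a$ the weight $\pm w_a$ and every other vertex the weight $0$, and then add $b$ to all weights in $V_1$. A small change in $b$ makes all sums non-zero without changing any label. So every halfspace is a threshold function. For $C_{n,d}$ with $3\mid d$, we use blocks of $d/3$ symbols as vertices.

\begin{proof}[Proof of Theorem~\ref{thm:learn}]
We may assume that $\del<1$ and $\eps\le1/6$. Take $N=\max\{2n+1,\lceil\eps^{-C'}\rceil\}$, where $C'$ is large enough that $1/\eps\le N^{\del/2}$ and that Theorem~\ref{thm:relax} applies with $\del/2$. Let $m=\lceil N^{3/2+\del/2}\rceil$ and $M=2m$.

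The classifier stores two samples $(x_t,y_t)_{t\le m}$ and $(x'_t,y'_t)_{t\le m}$. Given a query, it substitutes the query for $x'_t$ at a uniformly random position $t$. It then lists the pairs $\{x_t,x'_t\}$ in order, using a random sign $\sigma_t$ to order the two members of the $t$th pair. It builds $\mathcal H$ for this list and finds $u\in\mathcal H$ maximizing $\sum_t y_tu(x_t)$. Finally it answers with a random sign whose mean is the value of $u$ at the position of the query.

Suppose that the query and its label are drawn from $\mathcal D$, and let this label replace the corresponding $y'_t$. The labeled list is then an independent sample, and it is independent of $\sigma$ and of the position of the query. The vector $u$ does not depend on that position. Hence the expected product of the answer and the label is $\frac1m\E\sum_t y'_tu(x'_t)$. If $\tilde y_1,\dots,\tilde y_M$ are the labels in the order of the list, then
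\[
\sum_t\big(y_tu(x_t)-y'_tu(x'_t)\big)=\sum_t\sigma_t\tilde y_{2t-1}u_{2t-1}-\sum_t\sigma_t\tilde y_{2t}u_{2t}.
\]
By Jensen's inequality, dropping coordinates does not increase a Rademacher average. So the right side has expectation at most $2\Rad(\mathcal H)\le4\eps m$ for every fixed list. Since $\mathcal H$ contains the best halfspace, $\frac1m\E\sum_ty_tu(x_t)\ge1-2\,\opt$. The expected error is therefore at most $\opt+2\eps$.

Fix all random choices in advance, so that the classifier is deterministic. Since $\opt\le1/2$, Markov's inequality shows that its error is at most $\opt+3\eps$ with probability at least $\eps$. We build $O(1/\eps)$ independent classifiers and return the one that does best on $O(\eps^{-2}\log(1/\eps))$ further examples. Its error is at most $\opt+4\eps$ with probability $9/10$. We have used $O(N^{3/2+\del})$ examples, and rescaling $\eps$ gives the theorem.
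\end{proof}

\section{Comparison with spectral refutation}
\label{sec:spectral}

This section is informal and is not used in the proofs.

To refute a 3-XOR instance one bounds $\sum_e\sigma_ex_ix_jx_k$ by applying Cauchy--Schwarz over $k$. The variable $x_k$ disappears because it is a common factor. What remains is a bilinear form whose rows are pairs $(i,\tilde i)$ and whose columns are pairs $(j,\tilde j)$. With $M$ random triples it has about $M^2/N$ terms on $N^2$ rows, so it is dense enough for a spectral bound when $M\gg N^{3/2}$.

In a threshold function, the dependence on $k$ is not a common factor. If the weights are integers with $\ell$ binary digits, the Fourier expansion of the sign function writes $f$ as a combination of product functions with total coefficient $O(\ell)$. But $\ell$ may have to be linear in $n$, since the inequalities $w_1,w_2>0$ and $w_{a+2}>w_{a+1}+w_a$ can all be imposed by $3$-sparse examples.

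Replacing $w(k)$ by $w(Z)-w(R)$ removes the dependence on $k$, at the price of adding $R$ to the row and $Z$ to the column. If a row determines $k$, the matrix is too sparse to be useful. This rules out the obvious choice, in which $-R$ and $Z$ come from the other two vertices of a third triple through $k$: in a random instance with $N^{3/2+\del}$ triples and small $\del$, three neighbors determine a vertex. In a random instance one can expand the shares again and again along a tree. In an arbitrary instance, short cycles can cancel the gain from an expansion. The walk $Z_t$ uses these same cycles to re-randomize a share.

\section{Analysis of the iterated splitting algorithm}
\label{sec:analysis}

Until the final proof, $E$ is a large linear family. We may assume that $1/\eps$ is an integer, that $\eps$ is small in terms of $\del$, and that $N\ge\eps^{-C}$ with $C$ large in terms of $\del$.

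\subsubsection*{Step 1: random signs}

We use the matrix Bernstein inequality \cite[Theorem 6.1.1]{Tro15}. Let $S_k$ be independent $d_1\times d_2$ random matrices with mean zero and $\|S_k\|\le a$. If $\|\sum_k\E S_kS_k^T\|$ and $\|\sum_k\E S_k^TS_k\|$ are at most $v$, then
\[
\E\Big\|\sum_kS_k\Big\|\le\sqrt{2v\ln(d_1+d_2)}+\tfrac13a\ln(d_1+d_2).
\]

\begin{lem}
\label{lem:rad}
The set $\mathcal K$ of every experiment satisfies $\Rad(\mathcal K)=O_\del(N^{-\eta/2}\sqrt{\log N})\,|E|$.
\end{lem}

\begin{proof}
Draw a cell $c$ and two conditionally independent items $(e,L)$ and $(\tilde e,\tilde L)$ of $c$. Let $\tilde{\mathcal G}$ be the event $\mathcal G$ for the second item. For $u\in\mathcal K$ and fixed signs $\sigma$, Cauchy--Schwarz and the constraints $W_c\succeq\phi_c\phi_c^T$ give
\[
\Big(\frac{\langle\sigma,u\rangle}{|E|}\Big)^2
\le\E_c\Big(\E[\sigma_e\1_{\mathcal G}\phi_c(e,L)\mid c]\Big)^2
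\le\E\big[\sigma_e\sigma_{\tilde e}\1_{\mathcal G}\1_{\tilde{\mathcal G}}\,W(\text{row},\text{column})\big].
\]
The entries of $W$ are at most $1$ in absolute value, so by (\ref{eq:H1}) the terms with $e=\tilde e$ contribute at most $N^{-\eta}$. Write the rest as $\sum_k\langle S_k,W\rangle$, where $S_k$ collects the terms with a given value of $k$. The matrices $S_k$ have mean zero over $\sigma$. They are independent, since they involve disjoint sets of triples. Let $A_k$ be $S_k$ with all signs set to $1$, so that $|S_k|\le A_k$ entrywise.

Define probability distributions on rows and columns by
\[
\mu_1=P(R)P(i,L\mid R)P(\tilde i,\tilde L\mid R),\qquad
\mu_2=P(Z)P(j\mid Z)P(\tilde j\mid Z).
\]
Since $E$ is linear, $k$ together with a row or a column determines $e$ and $\tilde e$. A non-zero row sum of $A_k$ is at most
\[
P(R)P(k\mid R)\,P(e\mid k,R)P(\tilde e\mid k,R)\,P(L\mid i,R)P(\tilde L\mid\tilde i,R)\le N^{-2\eta}\mu_1
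\]
by (\ref{eq:H2}). A column sum of $A_k$ is at most
\[
\sum_RP(Z)P(k\mid Z)P(R\mid k,Z)\,P(e\mid k,R)P(\tilde e\mid k,R)\le N^{-2\eta}\mu_2,
\]
where the sum is over those $R$ for which both triples satisfy (\ref{eq:H3}).

Let $D_1$ be the diagonal matrix whose entries are $\mu_1$ plus the row sums of $\sum_kA_k$, and define $D_2$ in the same way from $\mu_2$ and the column sums. Both have trace at most $2$. Discard the indices at which they vanish, and write $\bar A=D_1^{-1/2}AD_2^{-1/2}$ for any matrix $A$. The matrix $\sum_k\bar A_k\bar A_k^T$ is similar to $\sum_kD_1^{-1}A_kD_2^{-1}A_k^T$. The latter is non-negative and has row sums at most $N^{-2\eta}$, because
\[
D_2^{-1}A_k^T\1\le N^{-2\eta}\1\qquad\text{and}\qquad\sum_kD_1^{-1}A_k\1\le\1 .
\]
So $\|\sum_k\bar A_k\bar A_k^T\|\le N^{-2\eta}$, and in the same way $\|\sum_k\bar A_k^T\bar A_k\|\le N^{-2\eta}$. By entrywise domination, the matrices $\bar S_k$ satisfy the hypotheses of the matrix Bernstein inequality with $a=N^{-\eta}$ and $v=N^{-2\eta}$. Thus $\E\|\sum_k\bar S_k\|=O_\del(N^{-\eta}\log N)$. Finally, $\gamma_2(W)\le1$ gives
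\[
\sum_k\langle S_k,W\rangle\le\sqrt{\mathrm{tr}D_1\cdot\mathrm{tr}D_2}\ \Big\|\sum_k\bar S_k\Big\|\le2\Big\|\sum_k\bar S_k\Big\|,
\]
and the lemma follows from Jensen's inequality.
\end{proof}

\subsubsection*{Step 2: comparing three numbers}

The three \emph{views} of an outcome are $(i,L,R)$, $(j,Z)$ and $(k,R,Z)$. A \emph{product function} has the form $U_1U_2U_3$, where $U_a$ is a function of the $a$th view with values in $[-1,1]$. For a function $\Phi$ of the outcome, let $\|\Phi\|_*$ be the least sum of absolute coefficients in an expression of $\Phi$ as a linear combination of product functions. Then $\|\Phi\Phi'\|_*\le\|\Phi\|_*\|\Phi'\|_*$. Moreover,
\begin{equation}
\label{eq:atoms}
\text{the function }\ e\mapsto\E[\1_{\mathcal G}\Phi\mid e]\ \text{ lies in }\ \|\Phi\|_*\cdot\mathcal K .
\end{equation}
It suffices to check this for $\Phi=U_1U_2U_3$. Take $\phi=\Phi$, and let $W$ be the rank-one matrix with entries $U_1(i,L,R)U_1(\tilde i,\tilde L,R)\cdot U_2(j,Z)U_2(\tilde j,Z)$. Then $W_c\succeq0$ and $\phi_c\phi_c^T=U_3(c)^2W_c\preceq W_c$.

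\begin{lem}
\label{lem:test}
Let $\alpha_a$ be a real function of the $a$th view for $a=1,2,3$, and let $1/\rho$ be a positive integer. There is a $\{0,1\}$-valued function $T$ with $\|T\|_*=O_\del(\rho^{-1}\log^3N)$ such that
\[
T=\1[\alpha_1+\alpha_2+\alpha_3>0]\qquad\text{whenever}\qquad|\alpha_1+\alpha_2+\alpha_3|>\rho|\alpha_3| .
\]
\end{lem}

\begin{proof}
Place the distinct values of $\alpha_1$ and $-\alpha_2$ in increasing order at the leaves of a complete binary tree of depth $O_\del(\log N)$, padding with larger values if necessary. Then $\alpha_1+\alpha_2>0$ if and only if some node has $-\alpha_2$ in its left subtree and $\alpha_1$ in its right subtree, and this node is unique. Let $\Pi_l$ indicate that there is such a node at depth $l$. Give independent random signs to the nodes of depth $l$. Let $U_1$ be the sign of the node that has $\alpha_1$ in its right subtree, let $U_2$ be the sign of the node that has $-\alpha_2$ in its left subtree, and let either be $0$ if there is no such node. Then $\Pi_l=\E U_1U_2$, so $\|\Pi_l\|_*\le1$. The same argument shows that any comparison between functions of two different views has norm $O_\del(\log N)$.

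For each internal node choose a number that separates its two subtrees. Let $\beta_1$ be $\alpha_1$ minus the number at its ancestor of depth $l$. Let $\beta_2$ be $\alpha_2$ plus the number at the ancestor of $-\alpha_2$ of depth $l$. For fixed $l$ these are functions of the first and second views. When $\Pi_l=1$ they are non-negative and have sum $\alpha_1+\alpha_2$.

Suppose that $\alpha_3<0$. Let $z$ be the largest integer in $[0,1+1/\rho]$ with $z\rho|\alpha_3|\le\beta_1$, and put
\[
T=\sum_l\Pi_l\cdot\1\big[z\rho|\alpha_3|+\beta_2>|\alpha_3|\big].
\]
If $T=1$ then $\alpha_1+\alpha_2>|\alpha_3|$. If $\alpha_1+\alpha_2>(1+\rho)|\alpha_3|$ then $T=1$, because either $z=1+1/\rho$ or $z\rho|\alpha_3|>\beta_1-\rho|\alpha_3|$. For fixed $l$, the event that $z$ takes a given value is a difference of at most two comparisons between the first and third views. For fixed $l$ and $z$, the last factor is a comparison between the second and third views. This gives the bound on the norm.

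If $\alpha_3>0$, negate all three numbers and take the complement. If $\alpha_3=0$, use $\sum_l\Pi_l$. The third view determines which of the three cases applies.
\end{proof}

\subsubsection*{Step 3: selected outcomes are hidden}

We need three elementary facts. The first two are pointwise forms of standard entropy inequalities. If $A$ takes at most $N^\ell$ values, then
\begin{equation}
\label{eq:range}
\Pr[h(A\mid B)\ge\ell+\eta]\le N^{-\eta}.
\end{equation}
For any $A,B,B'$ the ratio $P(A\mid B)/P(A\mid B,B')$ has expectation at most $1$, so
\begin{equation}
\label{eq:mono}
\Pr[h(A\mid B,B')>h(A\mid B)+\eta]\le N^{-\eta}.
\end{equation}

\begin{lem}
\label{lem:order}
Let $\Omega$ be a finitely supported random variable, and let $\Omega'$ be a conditionally independent copy of $\Omega$ given some function $Q$ of $\Omega$. Let $\mathcal A$ be a set of values of $\Omega$, let $\psi$ be a real function, and let $q>0$. The probability that $\Omega\in\mathcal A$ and
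\[
\Pr[\Omega'\in\mathcal A,\ \psi(\Omega')\le\psi(\Omega)\mid\Omega]<q
\]
is less than $q$.
\end{lem}

\begin{proof}
Condition on $Q$. Among the values of $\Omega$ with the stated property, take one that maximizes $\psi$. All values with the property are counted in its conditional probability, which is less than $q$.
\end{proof}

Now fix weights $w$ for which $s$ never vanishes, and write $s=s(e)$. We treat splittings and walks in the same way and call both \emph{trials}. A trial has a random owner, score and error, and a fixed stage and cap:
\begin{center}
\begin{tabular}{l|l|l}
 & splitting $(v;L,R)$ & walk $Z_t$, $t\le\bar t+1$, of an oriented\\
 & of level $r\le\bar r+1$ & splitting of level $r\le\bar r$\\ \hline
owner & $v$ & $X$\\
score & $h(v\mid L)+h(v\mid R)$ & $h(Z_t\mid X)$\\
error & $|w(v)-w(L)-w(R)|$ & $|w(X)-w(Z_t)|$\\
stage & $r(\bar t+1)$ & $r(\bar t+1)+t$\\
cap & $3$ & $\bar r+3$
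\end{tabular}
\end{center}
For a stage $\nu$ put
\[
p_\nu=\eps^{2\cdot13^\nu},\qquad B_\nu=10^\nu .
\]
There are $O_\del(1)$ stages, so we may assume that $2N^{-\eta}\le p_\nu$ for all of them. By (\ref{eq:range}), a score exceeds its cap with probability at most $2N^{-\eta}$.

A \emph{target} is a non-negative multiple of $\eta$. Consider a trial of stage $\nu$ with owner $o$, and a target $g$ that does not exceed the cap. Let $\tau_g(o)$ be the least $\tau\ge0$ such that
\[
\Pr[\text{score}\ge g,\ \text{error}\le\tau\mid o]\ge p_\nu,
\]
and let $\tau_g(o)=\infty$ if there is none. The \emph{tilt} of the trial at $g$ is the indicator of the event $\{\text{score}\ge g,\ \text{error}\le\tau_g(o)\}$ divided by its conditional probability given $o$. We set the tilt to $0$ when $\tau_g(o)=\infty$. The tilt lies in $[0,1/p_\nu]$, and it has conditional mean $1$ whenever $\tau_g(o)$ is finite.

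Let $\lambda\in[1,2]$ be a number to be chosen in Step 4. We say that $e$ \emph{affords} the target $g$ in the trial if
\begin{equation}
\label{eq:afford}
|s|>\frac{\tau_g(o)}{\lambda B_\nu}.
\end{equation}
Here the owner of a splitting is taken to be the vertex of $e$ in the class of the root, and the owner of a walk is $X$. Targets above the cap are never afforded. However the trial is coupled with $e$, every target $g$ satisfies
\begin{equation}
\label{eq:star}
\Pr\big[e\text{ does not afford }g,\ \ \text{score}\ge g,\ \ \text{error}<B_\nu|s|\big]\le p_\nu .
\end{equation}
Indeed, if $g$ is at most the cap then the event forces the error to be less than $\tau_g(o)$, and we use the minimality of $\tau_g(o)$. Otherwise the score exceeds the cap.

We now define the selection. Let $G_r$ be the largest target that $e$ affords in any splitting of level $r$, or $-\infty$ if there is none. The splittings of level $0$ have error $0$, so $G_0\ge0$. Let $r$ be the first level with $G_{r+1}\le G_r$. Since $r\eta\le G_r\le3$, we have $r\le\bar r$. We say that $e$ \emph{selects} the target $g=G_r$ and the first splitting of level $r$, in a fixed order, in which it affords $g$.

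Similarly, given an oriented splitting and $(e,X)$, let $G'_t$ be the largest target afforded in the walk $Z_t$. The walk $Z_0$ has error $0$, so $G'_0\ge0$. Let $t$ be the first length with $G'_{t+1}\le G'_t$. Then $t\le\bar t$, and we say that $(e,X)$ \emph{selects} the length $t$ and the target $g'=G'_t$.

An \emph{index} consists of an experiment, a target $g$ for its splitting and a target $g'$ for its walk, neither above its cap. There are $O_\del(1)$ indices. For a given index, let $\omega$ and $\omega'$ be the tilts of the splitting at $g$ and of the walk at $g'$. Let $\mathcal S$ be the event that $e$ selects this splitting and $g$, and that $(e,X)$ selects this length and $g'$.

\begin{prop}
\label{prop:hide}
Fix an index, and let $\nu$ be the stage of its walk. The probability that $\mathcal S$ and $\mathcal O$ hold, that $\omega\omega'>0$, and that the outcome is not hidden is at most $p_\nu^3$.
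\end{prop}

\begin{proof}
Write $p=p_\nu$, $B=B_\nu$ and $q=p^4$. The walk $Z_{t+1}$ and the two derived splittings have stages greater than $\nu$. So for these trials, (\ref{eq:star}) applies to errors below $10B|s|$ and gives the bound $p^{13}=pq^3$. Also $2N^{-\eta}\le pq^3$.

Let $\mathcal A$ be the event that $\mathcal S$ and $\mathcal O$ hold and $\omega>0$. It depends only on $\Omega=(e,L,R)$. Let $\mathcal A^+$ be the event that in addition $\omega'>0$. Note that
\[
w(X)-w(Y)=s-\big(w(i)-w(L)-w(R)\big).
\]
By (\ref{eq:afford}) we therefore have, on $\mathcal A$,
\begin{equation}
\label{eq:onA}
h(i\mid L)+h(i\mid R)\ge g,\qquad|w(i)-w(L)-w(R)|<2B|s|,\qquad|w(X)-w(Y)|<3B|s|,
\end{equation}
and on $\mathcal A^+$ also
\begin{equation}
\label{eq:onAplus}
h(Z\mid X)\ge g',\qquad|w(X)-w(Z)|<2B|s| .
\end{equation}
We first show that the following three inequalities hold on $\mathcal A^+$, outside an event of probability $O_\del(q)$:
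\begin{align}
h(Z\mid Y)&\le g'+2\eta,\label{eq:one}\\
h(k\mid Z)+h(k\mid R)&\le g+\eta,\label{eq:two}\\
h(e\mid k,Z)&\le h(e\mid k,R)+4\eta.\label{eq:three}
\end{align}

\emph{Proof of (\ref{eq:one}).} Let $\mathcal A'\subseteq\mathcal A$ be the set of values of $\Omega$ given which the event $\{\omega'>0,\ h(Z\mid Y)>g'+2\eta\}$ has probability at least $q$. Let $\Omega'$ be a conditionally independent copy of $\Omega$ given $Y$, with sum $s'$ and share $X'$. Let $Z'$ be the result of $t$ steps from $X'$. Then $(X,Z')$ is distributed as $(X,Z_{t+1})$, and $(Y,Z')$ is distributed as $(Y,Z)$.

By Lemma~\ref{lem:order} with $\psi=|s|$, the following hold together with probability at least $(\Pr[\mathcal A']-q)q^2$:
\[
\Omega,\Omega'\in\mathcal A',\qquad|s'|\le|s|,\qquad|w(X')-w(Z')|<2B|s'|,\qquad h(Z'\mid Y)>g'+2\eta .
\]
On this event, (\ref{eq:onA}) for $\Omega$ and $\Omega'$ gives $|w(X)-w(Z')|<8B|s|$. Since $Z'$ is independent of $X$ given $Y$, (\ref{eq:mono}) gives
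\[
h(Z'\mid X)\ge h(Z'\mid X,Y)-\eta=h(Z'\mid Y)-\eta>g'+\eta,
\]
except with probability $N^{-\eta}$. But on $\mathcal S$ the target $g'+\eta$ is not afforded in the walk $Z_{t+1}$. By (\ref{eq:star}),
\[
(\Pr[\mathcal A']-q)q^2\le pq^3+N^{-\eta}\le q^3 .
\]
So $\Pr[\mathcal A']\le2q$, and (\ref{eq:one}) fails on $\mathcal A^+$ with probability at most $3q$.

\emph{Proof of (\ref{eq:two}).} The left side is the score of the derived splitting $(k;Z,-R)$. On $\mathcal A^+$ its error is less than $2B|s|$, and $e$ does not afford $g+\eta$ in it. Apply (\ref{eq:star}).

\emph{Proof of (\ref{eq:three}).} Let $R'$ be as in Definition~\ref{def:exp}. Then $(k,R',Z)$ is a conditionally independent copy of $(k,R,Z)$ given $(k,Z)$. Apply Lemma~\ref{lem:order} with $\psi=|w(k)+w(R)-w(Z)|$ to each of the sets $\{z\eta\le h(k\mid R)<(z+1)\eta\}$, for integers $0\le z\le1/\eta$. By (\ref{eq:range}) these sets cover all but $N^{-\eta}$ of the probability. So, outside an event of probability $O_\del(q)$, the conditional probability given $(e,L,R,Z)$ that
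\begin{equation}
\label{eq:copy}
|w(k)+w(R')-w(Z)|\le|w(X)-w(Z)|\qquad\text{and}\qquad h(k\mid R')\ge h(k\mid R)-\eta
\end{equation}
is at least $q$.

Suppose that $\mathcal A^+$ and (\ref{eq:copy}) hold. Then $|w(R)-w(R')|<4B|s|$, so the derived splitting $(i;L,R')$ has error less than $6B|s|$. By (\ref{eq:star}) its score is less than $g+\eta$, except with probability $pq^3$. Comparing with (\ref{eq:onA}) gives $h(i\mid R')\le h(i\mid R)+\eta$. Since $R'$ is independent of $e$ given $(k,Z)$, two applications of (\ref{eq:mono}) now give
\begin{align*}
h(e\mid k,Z)=h(e\mid k,Z,R')
&\le h(e\mid k,R')+\eta\\
&=h(i\mid R')+h(e\mid i,R')-h(k\mid R')+\eta\\
&\le h(i\mid R)+h(e\mid i)-h(k\mid R)+4\eta\\
&=h(e\mid k,R)+4\eta .
\end{align*}
The last line uses the independence of $R$ and $e$ given $i$. Thus $\mathcal A^+$, (\ref{eq:copy}) and the failure of (\ref{eq:three}) occur together with probability at most $2pq^3$. Dividing by $q$, we see that (\ref{eq:three}) fails on $\mathcal A^+$ with probability $O_\del(q)$.

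\emph{Conclusion.} We work on $\mathcal A^+$ and assume (\ref{eq:one})--(\ref{eq:three}). Each use of (\ref{eq:range}) or (\ref{eq:mono}) below discards a further event of probability $N^{-\eta}$. Put
\[
a=h(e\mid j,L),\quad b=h(k\mid R),\quad a'=h(e\mid k,R),\quad b'=h(j\mid L),\quad\Delta=h(e\mid i).
\]
By (\ref{eq:range}), and since $E$ is large,
\[
b,b'\le1+\eta,\qquad\Delta=\log_N|E|-h(i)\ge\tfrac12+10\eta .
\]
Expanding each of $h(e\mid L)$ and $h(e\mid R)$ in two ways gives $a+b'=h(i\mid L)+\Delta$ and $a'+b=h(i\mid R)+\Delta$. Hence, by (\ref{eq:onA}) and then (\ref{eq:orient}),
\begin{equation}
\label{eq:sum}
(a+b)+(a'+b')\ge g+2\Delta,\qquad a+b\ge g/2+\Delta .
\end{equation}
Next, $h(Z\mid e,Y)\ge h(Z\mid e,Y,R)-\eta=h(Z\mid X)-\eta$ by (\ref{eq:mono}). Together with (\ref{eq:mono}), (\ref{eq:onAplus}) and (\ref{eq:one}), this gives
\begin{equation}
\label{eq:keep}
h(e\mid j,Z)\ge h(e\mid Y,Z)-\eta=a+h(Z\mid e,Y)-h(Z\mid Y)-\eta\ge a-4\eta .
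\end{equation}

Condition (\ref{eq:H2}) holds because $a'+b/2-h(i\mid R)=\Delta-b/2\ge\eta$.

For (\ref{eq:H3}) we use (\ref{eq:three}), the chain rule, (\ref{eq:keep}), (\ref{eq:two}) and (\ref{eq:sum}), in this order:
\begin{align*}
a'+\tfrac12h(k\mid Z)-h(j\mid Z)
&\ge h(e\mid k,Z)+\tfrac12h(k\mid Z)-h(j\mid Z)-4\eta\\
&=h(e\mid j,Z)-\tfrac12h(k\mid Z)-4\eta\\
&\ge a-\tfrac12(g+\eta-b)-8\eta\\
&\ge\Delta-\tfrac12b-\tfrac{17}2\eta\ \ge\ \eta .
\end{align*}

For (\ref{eq:H1}), linearity and (\ref{eq:mono}) give $h(e\mid j,Z)=h(k\mid j,Z)\le h(k\mid Z)+\eta$. With (\ref{eq:keep}) and (\ref{eq:two}) this yields $a+b\le g+6\eta$. So (\ref{eq:sum}) gives $a'\ge2\Delta-b'-6\eta\ge\eta$.

The discarded events have total probability $O_\del(p^4)$. This is at most $p^3$, since $\eps$ is small.
\end{proof}

\subsubsection*{Step 4: approximating a threshold function}

\begin{prop}
\label{prop:approx}
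For every threshold function $f$ there is $u\in\mathcal K_E$ with $\E|f(e)-u(e)|\le\eps$.
\end{prop}

\begin{proof}
We use the notation of Step 3 for the weights of $f$. For every $e$,
\begin{equation}
\label{eq:unity}
\sum_{\text{indices}}\E[\omega\omega'\1_{\mathcal S}\1_{\mathcal O}\mid e]=1 .
\end{equation}
To see this, note that $e$ selects exactly one splitting and one target $g$. Given $e$ and the two shares, exactly one orientation satisfies $\mathcal O$, and in that orientation exactly one pair $(t,g')$ is selected. Selected targets are afforded, so the corresponding values of $\tau$ are finite. Hence $\E[\omega'\mid e,L,R]=1$ and $\E[\omega\mid e]=1$.

Fix an index, and let $p$ and $B$ be the parameters of the stage of its walk. The event $\mathcal S$ is a Boolean function of $O_\del(1)$ comparisons $|s|>\theta$ of the form (\ref{eq:afford}). Each threshold $\theta$ is a function of $i$, $j$, $k$ or $X$, and so of a single view. Moreover, $\mathcal S$ implies the comparison with $\theta_0=\tau_{g'}(X)/(\lambda B)$, and we take the Boolean function to vanish whenever this comparison is false. Let $\Psi(x)$ be the same Boolean function applied to the comparisons $x>\theta$. Then
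\[
f(e)\1_{\mathcal S}=\Psi(s)-\Psi(-s).
\]

Let $\xi$ be the cube of the smallest $p_\nu$. Call an outcome \emph{separated} if $\big||s|-\theta\big|\ge\xi\theta$ for all of its finite thresholds $\theta$. For one threshold $\theta=\tau/(\lambda B_\nu)$, this fails when $\big|\lambda B_\nu|s|-\tau\big|<\xi\tau$. Such $\lambda$ form an interval of length $2\xi\tau/(B_\nu|s|)$, which is at most $8\xi$ if the interval meets $[1,2]$. The experiments and the numbers $\tau$ do not depend on $\lambda$. By averaging, we can choose $\lambda$ so that, for all indices at once, the outcome is separated except with probability $O_\del(\xi)$.

Now write $s=\alpha_1+\alpha_2+\alpha_3$, where
\[
\alpha_1=w(i)-w(R),\qquad\alpha_2=w(j)+w(Z),\qquad\alpha_3=w(X)-w(Z)
\]
are functions of the three views. In a comparison $\pm s>\theta$ with $\theta$ finite, subtract $\theta$ from the summand whose view determines it, using the third view for functions of $k$ or $X$. Replace the comparison by the test of Lemma~\ref{lem:test} with $\rho=\xi/(6B)$. Where $\theta=\infty$, replace it by $0$. This turns $\Psi(s)-\Psi(-s)$ into a function $\Phi$ with $|\Phi|\le1$ and $\|\Phi\|_*\le(\log N/\eps)^{O_\del(1)}$.

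We claim that $\Phi=f(e)\1_{\mathcal S}$ on every separated outcome with $\omega'>0$. On such an outcome $\theta_0$ is finite and $|\alpha_3|\le2B\theta_0$. Let $x\in\{s,-s\}$. In the test for $x>\theta_0$, the sum is non-zero and has absolute value at least $\xi\theta_0$, while the third number has absolute value at most $(2B+1)\theta_0$. So this test is correct. If it is negative, then $\Psi(x)$ and its replacement both vanish. If it is positive, then $|\alpha_3|\le2Bx$. For any other finite threshold $\theta$ we have $|x-\theta|\ge\xi\theta$, and hence also $|x-\theta|\ge\xi x/2$. The third number in its test has absolute value at most
\[
|\alpha_3|+\theta\le(4B+1)|x-\theta|/\xi<|x-\theta|/\rho .
\]
So all the tests are correct, and the claim follows.

Define
\[
u(e)=\sum_{\text{indices}}\E[\1_{\mathcal G}\,\omega\omega'\Phi\mid e].
\]
The tilts $\omega$ and $\omega'$ are functions of the first and third views, and each is at most $1/p$. So the norms $\|\omega\omega'\Phi\|_*$ add up to at most $(\log N/\eps)^{O_\del(1)}\le N^{\eta/4}$, and $u\in\mathcal K_E$ by (\ref{eq:atoms}). By (\ref{eq:unity}), the claim and Proposition~\ref{prop:hide},
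\[
\E|f(e)-u(e)|\le\sum_{\text{indices}}\E\big[\omega\omega'\,|f(e)\1_{\mathcal S}\1_{\mathcal O}-\1_{\mathcal G}\Phi|\big]
\le\sum_{\text{indices}}p^{-2}\big(p^3+O_\del(\xi)\big)=O_\del(\eps^2),
\]
which is at most $\eps$.
\end{proof}

It remains to put the pieces of the list together.

\begin{proof}[Proof of Theorem~\ref{thm:relax}]
After the groups are removed, each entry shares a pair of vertices with fewer than $3\lceil N^\eta\rceil$ others, so the greedy coloring succeeds. The families that are not large contain at most $6N^{3/2+12\eta}\le6N^{-\eta}M\le\eps M$ entries in total.

Let $f$ be a threshold function. On the groups whose common pair avoids $V_a$, it compares a number determined by the group with the weight of a vertex of $V_a$. The first paragraph of the proof of Lemma~\ref{lem:test} writes this sign matrix as a combination of rank-one matrices with entries in $[-1,1]$ and total coefficient $O(\log N)$. Its $\gamma_2$-norm is therefore at most $N^{\eta/4}$. On each large family we apply Proposition~\ref{prop:approx}. So $f$ is within $\ell_1$-distance $2\eps M$ of $\mathcal H_0$, and it belongs to $\mathcal H$.

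The set $\mathcal H_0$ is a product over the pieces, so its Rademacher average is the sum of theirs. By Lemma~\ref{lem:rad}, the large families contribute $O_\del(N^{-\eta/4}\sqrt{\log N})M$. For the groups we use Grothendieck's inequality, as in \cite{SS05}: for all real matrices $A$ and $W$,
\[
\langle A,W\rangle\le2\gamma_2(W)\max_{x,y}x^TAy,
\]
where $x$ and $y$ range over sign vectors. There are at most $2^{N^{-\eta}M+N}$ pairs $(x,y)$, and each gives a sum of at most $M$ independent random signs. So the groups contribute
\[
O\Big(N^{\eta/4}\sqrt{M(N^{-\eta}M+N)}\Big)=O(N^{-\eta/4}M).
\]
Thus $\Rad(\mathcal H_0)\le\eps M$ and $\Rad(\mathcal H)\le3\eps M$. Running the construction with $\eps/3$ in place of $\eps$ completes the proof.
\end{proof}

\end{document}
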